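\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pe}{\mathcal{P}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title{Entropic Measure and Wasserstein Diffusion\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, on every closed Riemannian manifold, a family of random probability measures of Gibbs type with respect to the Boltzmann entropy. On the circle these are the entropic measures of von Renesse and Sturm. They obey a change of variable formula under diffeomorphisms and an integration by parts formula. The latter yields a reversible diffusion on the Wasserstein space which has the Wasserstein distance as its intrinsic metric and solves the Dean--Kawasaki equation with a correction term. At low temperature this diffusion converges to the heat flow, with the same Gaussian fluctuations and the same large deviations as independent Brownian particles. We also prove that, from dimension two on, a reversible measure with bounded correction term can charge only finitely supported measures.
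\end{abstract}

\section{Introduction}

{\bf (a)}\ Let $M$ be a closed connected Riemannian manifold of dimension $d$ with normalized volume $m$. Let $\Pe$ be the space of probability measures on $M$ with the $L^2$-Wasserstein distance $d_W$. The heat equation is the gradient flow on $\Pe$ of the entropy $\Ent=\Ent(\,\cdot\,|m)$, see \cite{JKO98,Ott01}. Von Renesse and Sturm \cite{vRS09} proposed to construct the corresponding Langevin dynamics. This calls for a probability measure on $\Pe$ which gives a meaning to
\begin{equation}\label{formal}
d\Pp^\beta(\mu)=\frac1{Z_\beta}\,e^{-\beta\Ent(\mu)}\,d\Pp(\mu)
\end{equation}
and admits an integration by parts formula. They found such a measure for $d=1$, using the order of the real line, and derived from it the \emph{Wasserstein diffusion}. In this paper we carry out their programme for all $d$.

\medskip

{\bf (b)}\ Several approaches to $d\ge2$ are known. Sturm \cite{Stu11} defined an entropic measure by conjugating optimal transport potentials, and conjectured a change of variable formula for it. In \cite{Stu24} he proved that its large deviations are governed by $\Ent$. Lacking an integration by parts formula, he obtained a diffusion by relaxing the energy, and showed that it is non-constant on spheres and tori. Dello Schiavo \cite{DS22} proved closability for the Dirichlet--Ferguson measure; the resulting process consists of independent atoms with frozen masses. Over $\R^d$, Ren and Wang \cite{RW24} used images of Gaussian measures, and Ren, R\"ockner, Wang and Wittmann \cite{RRWW25} weighted these by $e^{-\Ent}$. None of these works gives an analogue of the change of variable formula of \cite{vRS09}, or the limit theorems for the dynamics described in (e).

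\medskip

{\bf (c)}\ For each $\beta>0$ we construct a measure $\Pp^\beta$ with full support in $\Pe$. It is the image of the entropic measure of the circle under an independent \emph{random space-filling curve}, parametrized by volume. The curve is chosen so that its law is quasi-invariant. A diffeomorphism $h$ of $M$ with Jacobian $J_h$ then does two things: it moves the curve, and it changes the parameter by a map of the circle whose derivative is $J_h$ along the curve. The second effect produces the entropy. For $h$ isotopic to the identity we obtain the \emph{change of variable formula} (Theorem \ref{cov})
$$\frac{d\Pp^\beta(h_*\mu)}{d\Pp^\beta(\mu)}=\exp\Big(\beta\int_M\log J_h\,d\mu\Big)\cdot Y_h(\mu).$$
The first factor is the one predicted by (\ref{formal}). The second is built from a product over gaps and from the density for the curve. If $d=1$, then $\Pp^\beta$ is exactly the measure of \cite{vRS09}.

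\medskip

{\bf (d)}\ The infinitesimal version is an \emph{integration by parts formula}. The logarithmic derivative of $\Pp^\beta$ along a vector field $\varphi$ is $\beta\int\dv\varphi\,d\mu+R_\varphi(\mu)$, and the correction $R_\varphi$ is small (Theorem \ref{ibp}):
$$\|R_\varphi\|_{L^2(\Pp^\beta)}=O(1+\beta^{1/2-1/d}),\qquad \|R_\varphi\|_{L^\beta(\Pp^\beta)}=o(\beta)\qquad(\beta\to\infty).$$
It follows that the Wasserstein Dirichlet form is closable, that its intrinsic metric is $d_W$, and that Varadhan's formula holds for open sets (Theorems \ref{form} and \ref{metric}). The associated diffusion is a martingale solution of
\begin{equation}\label{spde}
d\mu_t=\tfrac\beta2\Delta\mu_t\,dt+\tfrac12\mathfrak r(\mu_t)\,dt+\dv(\sqrt{\mu_t}\,dB_t),
\end{equation}
where $dB$ is space-time white noise and $\mathfrak r(\mu)$ acts on test functions by $\alpha\mapsto R_{\nabla\alpha}(\mu)$.

\medskip

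{\bf (e)}\ The two estimates in (d) determine the behaviour as $\beta\to\infty$ (Section 7). The measures $\Pp^\beta$ satisfy a large deviation principle with rate function $\Ent$. The process $(\mu_{t/\beta})$ converges to the heat flow or, after adding a smooth interaction energy, to the corresponding McKean--Vlasov gradient flow. Its equilibrium fluctuations and its sample path large deviations are those of $\beta$ independent Brownian particles.

\medskip

{\bf (f)}\ Some correction in (\ref{spde}) is unavoidable: for $\mathfrak r=0$ the only solutions are finite particle systems \cite{KLvR19}. For $d=1$ the correction is a bounded function of $\mu$. We show that this feature cannot be kept. If $d\ge2$, \emph{every} probability measure on $\Pe$ with bounded logarithmic derivatives is carried by finitely supported measures (Theorem \ref{rigid}).

For $d\ge2$ our construction involves auxiliary choices, although the limits in (e) do not depend on them. We make no claim about the measure of \cite{Stu11}, and we do not address ergodicity or uniqueness for (\ref{spde}).

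\medskip

\emph{Notation.} We write $\la f,\mu\ra=\int f\,d\mu$. Vector fields $\varphi$ are smooth, $e_{t\varphi}$ is the flow of $\varphi$, and $\|\varphi\|$ is its $C^{4d+7}$-norm. The $L^q$-norm of a random variable is $\|\cdot\|_q$. Constants $C$ may depend on $M$ and on test functions fixed in the argument at hand. They do not depend on $q$, nor on $\beta$ unless we say so.

\section{The Entropic Measure on the Circle}

\subsection{Gaps}

Let $S^1=\R/\mathbb Z$. Let $\xi$ be the subordinator with L\'evy measure $e^{-x}dx/x$ and let $x_0$ be an independent uniform point of $S^1$. Put
$$g(t)=x_0+\xi_{\beta t}/\xi_\beta\quad(0\le t\le1),\qquad \nu=g_*\mathrm{Leb}.$$
The law of $\nu$ is the entropic measure of \cite{vRS09}; here we denote it by $\Q^\beta$. It has full support in $\Pe(S^1)$ and is invariant under the isometries of $S^1$. Recall that on each time interval the normalized path of $\xi$ is independent of its total increment. The \emph{gaps} $I=\,]I_-,I_+[$ of $\nu$ are the components of the complement of its support. They correspond to the jumps of $g$, and their lengths add up to $1$.

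For $F:S^1\to\R$ let $[F]$ be the H\"older seminorm with exponent $1/d$. With $I$ running over the gaps, put
$$Y(F,\nu)=\prod_I\frac{e^{(F(I_-)+F(I_+))/2}}{\frac1{|I|}\int_Ie^F},\qquad
G(F,\nu)=\sum_I\Big[\frac{F(I_-)+F(I_+)}2-\frac1{|I|}\int_IF\Big]$$
and $S(\nu)=\sum_I|I|^{1/d}$. Each summand of $G$ and of $\log Y$ is bounded by the oscillation of $F$ on $I$. Thus
\begin{equation}\label{gapbound}
|\log Y(F,\nu)|\le[F]\,S(\nu),\qquad |G(F,\nu)|\le[F]\,S(\nu).
\end{equation}

\begin{lemma}\label{S}
For $q\ge\max(\beta,1)$ we have $\|S\|_q\le Cq^{1-1/d}$. The constant is uniform in $\beta\ge1$. In particular, $S$ has exponential moments of all orders.
\end{lemma}

\begin{proof}
The gaps of length at least $1/q$ contribute at most $q^{1-1/d}$. Let $S_0$ be the contribution of the others and let $\bar\beta=\max(\beta,1)$. The event $\{\bar\beta\le\xi_\beta\le2\bar\beta\}$ is independent of $\nu$. Its probability is positive, and is bounded below for $\beta\ge1$. On this event $q^{1/d}S_0\le\sum(qx/\bar\beta)^{1/d}$, summed over the jumps $x<2\bar\beta/q$ of $\xi$ up to time $\beta$. By the exponential formula for Poisson processes,
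$$\Ex\exp(q^{1/d}S_0)\le C\exp\Big(\beta\int_0^2(e^{x^{1/d}}-1)\frac{dx}x\Big)\le Ce^{C\beta}.$$
Now use $x^q\le q^qe^x$.
\end{proof}

\subsection{Change of Variables and a Variance Bound}

\begin{lemma}\label{cov1}
Let $k$ be an orientation preserving $C^1$-diffeomorphism of $S^1$ with $[\log k']<\infty$. Then for all bounded measurable $u$
$$\int u(k_*\nu)\,e^{\beta\la\log k',\nu\ra}\,Y(\log k',\nu)\,d\Q^\beta(\nu)=\int u\,d\Q^\beta .$$
\end{lemma}

\begin{proof}
For $k\in C^2$ this is \cite[Theorem 4.1]{vRS09}. In general, mollify $\log k'$ and add a normalizing constant. This gives smooth diffeomorphisms $k_n\to k$ in $C^1$ with $[\log k_n']\le[\log k']$. By the bound on the single summands, $Y(\log k_n',\nu)\to Y(\log k',\nu)$ whenever $S(\nu)<\infty$. For continuous $u$, which suffices, the claim follows from (\ref{gapbound}), Lemma \ref{S} and dominated convergence.
\end{proof}

\begin{lemma}\label{var}
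For $\beta\ge1$ we have $\|G(F,\cdot)\|_2\le C\,[F]\,(1+\beta^{1/2-1/d})$.
\end{lemma}

\begin{proof}
We may assume $[F]=1$ and, by Lemma \ref{S}, $\beta\ge4$. Let $n=\lfloor\beta\rfloor-1$ and $x_i=g(i/\beta)$ for $0\le i\le n$. These points cut $S^1$ into $n+1$ pieces. Call the pattern of gaps in the piece following $x_i$, rescaled to length one, the mark of $x_i$. The marks are independent of each other and of the points, and the first $n$ have the same law. A piece of length $\ell$ contributes at most $\ell^{1/d}S'$ to $|G|$, where $S'$ is the value of $S$ for its mark. Since $1\le\beta-n<2$, Lemma \ref{S} gives $\|S'\|_2\le C$ for all marks. In particular we may discard the last piece.

Condition on $x_0$ and $x_n$. The other points are then $n-1$ independent uniform points of the arc $[x_0,x_n]$, put in order. Glue the ends of this arc to form a circle. On it $F$ has one discontinuity, of size at most $1$. Any configuration of marked points on the new circle defines a sum $G$, to which a piece containing the discontinuity contributes at most $\ell^{1/d}S'+1$.

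Let $G^\circ$ be the sum obtained when $x_0$ is also replaced by a uniform point. Resampling one marked point affects at most six pieces, namely those touching its old or its new position. Hence $\|G-G^\circ\|_2\le C$. The configuration defining $G^\circ$ is rotation invariant in law, and each summand averages to zero over rotations. Hence $\Ex G^\circ=0$. In this configuration each of the six pieces has $\Ex\ell^{2/d}\le Cn^{-2/d}$ and contains the discontinuity with probability at most $C/n$. The Efron--Stein inequality gives $\Ex(G^\circ)^2\le Cn(n^{-2/d}+n^{-1})$.
\end{proof}

\section{A Random Diffeomorphism}

\subsection{Logarithmic Derivatives}

Smooth diffeomorphisms act on $\Pe$ by push forward. They act by left composition on the group $\mathcal D$ of $C^1$-diffeomorphisms of $M$. \emph{Cylinder functions} on these two spaces have the form
$$u(\mu)=f(\la\alpha_1,\mu\ra,\dots,\la\alpha_n,\mu\ra),\qquad u(\Phi)=f(\Phi(x_1),\dots,\Phi(x_n))$$
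with smooth $f$ and $\alpha_i$. Let $D_\varphi u$ be the derivative of $u$ along the action of $e_{t\varphi}$ at $t=0$. A probability measure $P$ on either space has \emph{logarithmic derivative} $V\in L^1(P)$ along $\varphi$ if $\int D_\varphi u\,dP=-\int uV\,dP$ for all cylinder functions. These functions form an algebra which is stable under the flow and generates the Borel $\sigma$-field. Hence $V$ is unique, and
\begin{equation}\label{integrated}
\int[u(e_{t\varphi}x)-u(x)]\,dP(x)=-\int_0^t\!\!\int u(e_{r\varphi}x)V(x)\,dP(x)\,dr
\end{equation}
holds for cylinder functions and then for all bounded measurable $u$. The next lemma is a simple version of a principle of Cruzeiro \cite{Cru83}.

\begin{lemma}\label{flow}
Let $A$ be a Borel set and $t\in\R$.

{\bf (i)} If $\|V\|_q\le aq$ for all $q\ge1$, then $P(e_{t\varphi}A)\le e\cdot P(A)^{\exp(-ea|t|)}$. Thus $P$ is quasi-invariant under the flow, and for small $|t|$ the densities are bounded in $L^2(P)$.

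{\bf (ii)} If $|V|\le a$, then $P(e_{t\varphi}A)\ge e^{-a|t|}P(A)$.
\end{lemma}

\begin{proof}
By (\ref{integrated}), $y(t)=P(e_{t\varphi}A)$ is Lipschitz and $|y'|\le\int_{e_{t\varphi}A}|V|\,dP$. This gives (ii). In case (i), H\"older's inequality with $q=\log(e/y)$ gives $|y'|\le ea\,y\log(e/y)$, which integrates to the stated bound. For small $|t|$ the exponent exceeds $2/3$, so the densities are bounded in weak $L^3$.
\end{proof}

\subsection{The Measures $\Pi^\beta$}

Quasi-invariant measures on diffeomorphism groups of manifolds were first constructed by Shavgulidze \cite{Sha88}. We need precise moment bounds and therefore give a separate construction. Put $K(\Phi)=\max(\Lip\Phi,\Lip\Phi^{-1})$.

\begin{theorem}\label{Pi}
There are probability measures $\Pi^\beta$, $\beta>0$, on $\mathcal D$ which are left invariant under isometries and have logarithmic derivatives $V_\varphi$ along all $\varphi$, such that

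{\bf (i)} $\int\exp(K^{2d+1})\,d\Pi^\beta\le C$;

{\bf (ii)} $\|V_\varphi\|_q\le Cq\|\varphi\|$ for all $q\ge1$;

{\bf (iii)} $\|V_\varphi\|_\beta\le o(\beta)\|\varphi\|$ as $\beta\to\infty$.
\end{theorem}

The random diffeomorphism will be an infinite composition $\psi_0\circ\psi_1\circ\cdots$ of independent factors. Each factor absorbs the low frequencies of a vector field and passes the rest on to the next one, as in a Nash--Moser iteration \cite{Mos66}.

We first fix the setting. Embed $M$ isometrically in some $\R^D$ and let $\iota$ be the inclusion. Choose $\delta>0$ such that the nearest point projection $\pi$ is smooth near $\{y:\dist(y,M)\le\delta\}$. For such $y$ let $B(y)$ be the orthogonal projection onto $T_{\pi(y)}M$, followed by the inverse of the restriction of $D\pi(y)$ to $T_{\pi(y)}M$.

For $z:M\to\R^D$ put $|z|_t=\|(1-\Delta)^{t/2}z\|_{L^2(m)}$. Vector fields are regarded as such maps. For $\Lambda\ge1$ let $P_\Lambda$ be the spectral projection onto $\{1-\Delta\le\Lambda^2\}$. Its range $E_\Lambda$ has dimension at most $C\Lambda^d$. Put
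$$\sigma=d+2,\qquad s=2\sigma+2d+2=4d+6 .$$
Then $H^\sigma\subset C^2$. If $\psi=\pi\circ z$ is a diffeomorphism and $v$ is a vector field, define
$$\zeta(z,v)=B(z)(v\circ\psi),\qquad \rho_\Lambda(z,v)=(d\psi)^{-1}D\pi(z)(1-P_\Lambda)\zeta(z,v).$$
Varying $z$ in the direction $\zeta$ varies $\psi$ in the direction $v\circ\psi$. The vector field $\rho_\Lambda$ measures the error caused by truncation:
\begin{equation}\label{split}
D\pi(z)\,P_\Lambda\zeta(z,v)=v\circ\psi-d\psi\cdot\rho_\Lambda(z,v).
\end{equation}
We use freely the Gagliardo--Nirenberg--Moser estimates for products and compositions in Sobolev spaces.

\begin{proof}[Proof of Theorem \ref{Pi}]
An exponent $p>d(2d+1)$, depending only on $d$, will be fixed in (e).

\smallskip
{\bf (a)} \emph{The factors.} Let $\Lambda_n=(n_0+n)!$ with $n_0$ large. For $n\ge1$ let $w_n\in E_{\Lambda_n}$ have Lebesgue density proportional to $e^{-U_n}$ on the ball $|w_n|_0<\Lambda_n^{-\sigma-1}$, where
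$$U_n=\big(1-\Lambda_n^{2\sigma+2}|w_n|_0^2\big)^{-p}.$$
Comparison with the ball of half the radius gives $\Ex e^{U_n}\le C2^{\dim E_{\Lambda_n}}$. Hence
\begin{equation}\label{small}
\|U_n\|_q\le C\Lambda_n^dq,\qquad |w_n|_t\le\Lambda_n^{t-\sigma-1}\quad(t\ge0).
\end{equation}
Put $z_n=\iota+w_n$ and $\psi_n=\pi\circ z_n$. Then $\psi_n$ is a diffeomorphism at $C^2$-distance at most $C/\Lambda_n$ from the identity. By the chain rule, the maps $\psi_1\circ\dots\circ\psi_n$ are bounded in $C^2$, uniformly bi-Lipschitz, and Cauchy in $C^1$.

Let $O\subset H^{s+1}$ be the open set of those $z$ for which $\max\dist(z,M)<\delta$ and $\pi\circ z$ is a diffeomorphism. On $O$ put
$$N(z)=1+|z|_{s+1}+\max\frac1{J_{\pi\circ z}}+\frac1{\delta-\max\dist(z,M)} .$$
This function is locally Lipschitz. It tends to $\infty$ at $\partial O$, because a $C^1$-limit of diffeomorphisms is a diffeomorphism if its Jacobian does not vanish. Let $\mathcal G$ be the centred Gaussian measure with Cameron--Martin space $H^{s+1+d}$. It is carried by $H^{s+1}$ and has full support there. Let $z_0$ have law proportional to $1_Oe^{-U(N)}\mathcal G$, where
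$$U(x)=x^p+b\log(1+x^{2p}/b),\qquad b=\beta/\sqrt{\log(2+\beta)}.$$
The second term of $U$ is needed only for (iii). Since $x^p\le U(x)\le x^p+x^{2p}$, the normalizing constant is bounded below uniformly in $\beta$. Writing $N=N(z_0)$, we get
\begin{equation}\label{tails}
\Ex e^{U(N)}\le C,\qquad \|N\|_q\le Cq^{1/p},\qquad NU'(N)\le 2p\min\{U(N),\,N^p+b\}.
\end{equation}

Take $z_0,z_1,\dots$ independent, and put $\psi_0=\pi\circ z_0$, $\Phi_n=\psi_0\circ\dots\circ\psi_n$ and $\Phi=\lim\Phi_n$. Since $K(\Phi_n)\le CN^d$ for all $n$, the law of $\Phi$ satisfies (i).

\smallskip
{\bf (b)} \emph{Lifting a vector field.} Fix $\varphi$ with $\|\varphi\|=1$ and a free parameter $\Lambda\ge1$. Define
\begin{align*}
X_0&=P_\Lambda\zeta(z_0,\varphi), & v_0&=\rho_\Lambda(z_0,\varphi),\\
X_n&=P_{\Lambda_n}\zeta(z_n,v_{n-1}), & v_n&=\rho_{\Lambda_n}(z_n,v_{n-1})\qquad(n\ge1).
\end{align*}
By (\ref{split}) and induction, varying $(z_0,\dots,z_n)$ in the direction $(X_0,\dots,X_n)$ varies $\Phi_n$ in the direction
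\begin{equation}\label{telescope}
\varphi\circ\Phi_n-d\Phi_n\cdot v_n .
\end{equation}
For $n\ge1$ write $\zeta=\zeta(z_n,v_{n-1})$ and $\eta=(1-P_{\Lambda_n})\zeta$. The Moser estimates give
$$|\zeta|_s\le C\big(|v_{n-1}|_s+|v_{n-1}|_\sigma|w_n|_s\big),\qquad
|v_n|_t\le C\big(|\eta|_t+|\eta|_\sigma|w_n|_{t+1}\big)\quad(t=\sigma,s).$$
Put $a_n=|v_n|_s+\Lambda_n^{s-\sigma}|v_n|_\sigma$. By (\ref{small}),
$$|v_{n-1}|_\sigma|w_n|_s\le a_{n-1}(n_0+n)^{s-\sigma}\Lambda_n^{-1}\le Ca_{n-1},$$
so that $|\zeta|_s\le Ca_{n-1}$. Moreover $|\eta|_\sigma\le\Lambda_n^{\sigma-s}|\zeta|_s$, $|w_n|_{s+1}\le\Lambda_n^{s-\sigma}$ and $|w_n|_{\sigma+1}\le1$. Therefore $a_n\le Ca_{n-1}$, and
\begin{equation}\label{decay}
|v_n|_\sigma\le C^{n+1}\Lambda_n^{\sigma-s}|v_0|_s .
\end{equation}

\smallskip
{\bf (c)} \emph{Divergence for the small factors.} For $n\ge1$ freeze $z_0,\dots,z_{n-1}$ and regard $X_n$ as a $C^1$ vector field in the variable $w_n$. Its divergence with respect to the law of $w_n$ is $V^{(n)}=\operatorname{tr}DX_n-X_nU_n$. The derivative $DX_n$ is a multiplication operator of norm at most $C|v_{n-1}|_\sigma$, followed by $P_{\Lambda_n}$. Thus
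$$|V^{(n)}|\le C|v_{n-1}|_\sigma\big(\Lambda_n^d+\Lambda_n^{\sigma+1}U_n^{1+1/p}\big).$$
By the choice of $s$, the series $\sum_nC^n\Lambda_{n-1}^{\sigma-s}\Lambda_n^{\sigma+1+2d}$ converges. So (\ref{small}) and (\ref{decay}) yield
\begin{equation}\label{inner}
\sum_{n\ge1}|V^{(n)}|\le|v_0|_s\,\Theta,\qquad\|\Theta\|_q\le Cq^{1+1/p},
\end{equation}
with a random variable $\Theta$ independent of $z_0$.

\smallskip
{\bf (d)} \emph{Divergence for the large factor.} Now let $\zeta=\zeta(z_0,\varphi)$ and $\eta=\zeta-X_0$. Since $\zeta$ is a smooth function of the uniformly bounded map $z_0$, we have $|\zeta|_{s+1}\le CN$, and hence $|\eta|_s\le CN/\Lambda$. There is an exponent $c\ge d$, depending only on $d$, such that
\begin{equation}\label{outer}
|v_0|_s\le CN^c/\Lambda,\qquad |X_0N|\le CN(1+N^c/\Lambda).
\end{equation}
The first bound holds because the $H^s$-norm of $(d\psi_0)^{-1}D\pi(z_0)$ is polynomially bounded in $N$. For the second, consider the terms of $N$ separately. The derivative of $|z_0|_{s+1}$ is at most $|X_0|_{s+1}\le CN$. For the other two terms write $X_0=\zeta-\eta$. In the direction $\zeta$, the function $\log J_{\psi_0}$ has the bounded derivative $(\dv\varphi)\circ\psi_0$, and $\dist(z_0,M)$ has derivative zero because $\zeta(x)\in T_{\psi_0(x)}M$. In the direction $\eta$, both terms have derivative at most $C|\eta|_s$ times a power of $N$.

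Freeze $(1-P_\Lambda)z_0$. The divergence of $X_0$ with respect to the conditional law of $P_\Lambda z_0$ is
$$V^{(0)}=\operatorname{tr}DX_0-\la P_\Lambda z_0,X_0\ra_{H^{s+1+d}}-U'(N)\,X_0N ,$$
and therefore
\begin{equation}\label{V0}
|V^{(0)}|\le C\Lambda^{2d}N^2+C\,NU'(N)\,(1+N^c/\Lambda).
\end{equation}

\smallskip
{\bf (e)} \emph{Conclusion.} Let $u$ be a cylinder function on $\mathcal D$. For each $j\le n$, integration by parts in finite dimensions gives
$$\Ex[X_j(u(\Phi_n))]=-\Ex[u(\Phi_n)V^{(j)}].$$
There are no boundary terms, as one sees by inserting a cutoff function of $N$ or of $U_j$. Sum over $j$ and let $n\to\infty$. By (\ref{telescope}), (\ref{decay}) and (\ref{inner}), the law of $\Phi$ has the logarithmic derivative $V_\varphi=\Ex[\sum_{j\ge0}V^{(j)}\,|\,\Phi]$. From (\ref{tails}) and (\ref{inner})--(\ref{V0}) we obtain
$$\|V_\varphi\|_q\le C\big(\|NU'(N)\|_q+\Lambda^{2d}q^{2/p}+\Lambda^{-1}q^{1+(c+1)/p}\big).$$
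By uniqueness, $V_\varphi$ does not depend on $\Lambda$. So we may choose $\Lambda=q^{(c+2)/p}$. With $p=2d(c+2)+3$ this gives
$$\|V_\varphi\|_q\le C\big(\|NU'(N)\|_q+q^{1-1/p}\big).$$
Now (ii) follows from (\ref{tails}).

Since $b=o(\beta)$, for (iii) it remains to show $\|N^p\|_\beta=o(\beta)$. If $\beta\ge1$ and $N^p>\beta^{3/4}$, then $U(N)\ge\frac b2\log\beta$. This event has probability at most $C\beta^{-b/2}$. By the Cauchy--Schwarz inequality,
$$\|N^p\|_\beta\le\beta^{3/4}+C\beta\exp\Big(-\frac{b\log\beta}{4\beta}\Big)=o(\beta).$$
Finally, compose $\Phi$ on the left with an independent Haar distributed isometry. This preserves all the bounds, and we let $\Pi^\beta$ be the resulting law.
\end{proof}

\section{The Entropic Measure on $M$ and the Change of Variable Formula}

\subsection{Space-Filling Curves}

\begin{lemma}
There is a $\frac1d$-H\"older curve $\gamma:S^1\to M$ with $\gamma_*\mathrm{Leb}=m$.
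\end{lemma}

\begin{proof}
For $d=1$ take a constant speed parametrization of $M$. Let $d\ge2$. Peano's curve $[0,1]\to[0,1]^d$ is $\frac1d$-H\"older and measure preserving \cite{Mil80}. Triangulate $M$. Each closed $d$-simplex $\Sigma$ is a bi-Lipschitz image of the cube. It is therefore filled by a $\frac1d$-H\"older curve whose occupation measure is comparable to $m|_\Sigma$. After a bi-Lipschitz time change the occupation measure is $\frac12m|_\Sigma$. Running this curve forth and back gives a loop of duration $m(\Sigma)$ through all points of $\Sigma$. Enumerate the simplices so that each one after the first meets an earlier one. Insert each loop, restarted at a common point, into the loop built so far.
\end{proof}

We fix this curve. For $\Phi\in\mathcal D$ we parametrize its image under $\Phi$ by volume:
$$\kappa_\Phi(t)=\int_0^tJ_\Phi(\gamma(r))\,dr,\qquad\gamma_\Phi=\Phi\circ\gamma\circ\kappa_\Phi^{-1}.$$
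Then $\kappa_\Phi$ is a $C^1$-diffeomorphism of $S^1$ with $\kappa_\Phi'\ge K(\Phi)^{-d}$. Consequently
\begin{equation}\label{curve}
(\gamma_\Phi)_*\mathrm{Leb}=\Phi_*(J_\Phi m)=m,\qquad[f\circ\gamma_\Phi]\le CK(\Phi)^2\Lip f .
\end{equation}
If $h$ is a diffeomorphism and $k=\kappa_{h\circ\Phi}\circ\kappa_\Phi^{-1}$, the chain rule gives
\begin{equation}\label{intertwine}
h\circ\gamma_\Phi=\gamma_{h\circ\Phi}\circ k,\qquad k'=J_h\circ\gamma_\Phi .
\end{equation}

\subsection{Definition and Support Properties}

\begin{definition}
Let $(\Phi,\nu)$ have law $\Pi^\beta\otimes\Q^\beta$. The \emph{entropic measure} $\Pp^\beta$ on $\Pe$ is the law of $\mu=(\gamma_\Phi)_*\nu$.
\end{definition}

\begin{proposition}\label{support}
{\bf (i)} If $d=1$, then $\Pp^\beta$ is the entropic measure of \cite{vRS09}.

{\bf (ii)} $\Pp^\beta$ has full support and is invariant under the isometries of $M$.

{\bf (iii)} $\Pp^\beta$-a.e.\ $\mu$ has no atoms, and its support has Hausdorff dimension zero.
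\end{proposition}

\begin{proof}
(i) In this case $\gamma_\Phi$ differs from $\gamma$ by an isometry of $S^1$.

(ii) For each $\Phi$ the map $\nu\mapsto(\gamma_\Phi)_*\nu$ is continuous and onto. For an isometry $h$ we have $\gamma_{h\circ\Phi}=h\circ\gamma_\Phi$.

(iii) For $0<t<t'<1$ the pair $(g(t),g(t'))$ has a density. By (\ref{curve}), the mean of $\mu\otimes\mu$ is thus absolutely continuous with respect to $m\otimes m$, and so it does not charge the diagonal. Lemma \ref{S} holds for every $d$, so a.s.\ $\sum_I|I|^\varepsilon<\infty$ for all $\varepsilon>0$. Removing the gaps longer than $r$ then leaves $O(r^{-\varepsilon})$ arcs of total length $O(r^{1-\varepsilon})$. Hence the support of $\nu$ has dimension zero, and so has its H\"older image.
\end{proof}

We record a bound for later use. Put $\theta=1-\frac1d+\frac2{2d+1}<1$. Lemma \ref{S} and Theorem \ref{Pi}(i) give
\begin{equation}\label{KS}
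\|K(\Phi)^2S(\nu)\|_q\le Cq^\theta\qquad\text{for }q\ge\max(\beta,1),
\end{equation}
with a constant which is uniform in $\beta\ge1$.

\subsection{The Change of Variable Formula}

By Thurston's theorem \cite{Thu74}, the group of smooth diffeomorphisms isotopic to the identity is simple. It is therefore generated by flows. By Theorem \ref{Pi} and Lemma \ref{flow}, each element $h$ has a density $Z_h>0$ with $\int H(h\circ\Phi)Z_h(\Phi)\,d\Pi^\beta=\int H\,d\Pi^\beta$ for all bounded measurable $H$.

\begin{theorem}\label{cov}
Let $h$ be a smooth diffeomorphism isotopic to the identity. Then $\Pp^\beta$ is quasi-invariant under $\mu\mapsto h_*\mu$. For all bounded measurable $u$,
$$\int u(h_*\mu)\,e^{\beta\la\log J_h,\mu\ra}\,Y_h(\mu)\,d\Pp^\beta(\mu)=\int u\,d\Pp^\beta,$$
where $Y_h(\mu)=\Ex\big[Z_h(\Phi)\,Y(\log J_h\circ\gamma_\Phi,\nu)\,\big|\,\mu\big]>0$.
\end{theorem}

\begin{proof}
Put $H(\Phi)=\int u((\gamma_\Phi)_*\nu)\,d\Q^\beta(\nu)$, so that $\int u\,d\Pp^\beta=\int H\,d\Pi^\beta$. By (\ref{curve}), Lemma \ref{cov1} applies to the map $k$ of (\ref{intertwine}). With $\mu=(\gamma_\Phi)_*\nu$ it gives
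\begin{equation}\label{H}
H(h\circ\Phi)=\int u(h_*\mu)\,e^{\beta\la\log J_h,\mu\ra}\,Y(\log J_h\circ\gamma_\Phi,\nu)\,d\Q^\beta(\nu).
\end{equation}
Multiply by $Z_h(\Phi)$ and integrate with respect to $\Pi^\beta$.
\end{proof}

\section{The Integration by Parts Formula}

\subsection{The Correction Term}

The correction term is the linear function of $\varphi$ given by
$$R_\varphi(\mu)=\Ex\big[\,G((\dv\varphi)\circ\gamma_\Phi,\nu)+V_\varphi(\Phi)\,\big|\,\mu\big].$$

\begin{theorem}\label{ibp}
For all vector fields $\varphi$ and all cylinder functions $u$,
\begin{equation}\label{ibpf}
\int D_\varphi u\,d\Pp^\beta=-\int u(\mu)\big[\beta\la\dv\varphi,\mu\ra+R_\varphi(\mu)\big]\,d\Pp^\beta(\mu).
\end{equation}
Moreover:

{\bf (i)} $\|R_\varphi\|_q\le C_\beta\,q\|\varphi\|$ for all $\beta>0$ and $q\ge1$;

{\bf (ii)} $\|R_\varphi\|_2\le C(1+\beta^{1/2-1/d})\|\varphi\|$ for $\beta\ge1$;

{\bf (iii)} $\|R_\varphi\|_\beta\le o(\beta)\|\varphi\|$ as $\beta\to\infty$.
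\end{theorem}

\begin{proof}
Take $h=e_{t\varphi}$ in (\ref{H}). We have $\log J_h=t\dv\varphi+O(t^2)$ in $C^1$. The summand of $\log Y$ belonging to a gap $I$ is at most $C|t|K^2|I|^{1/d}$ in absolute value. So we may differentiate $\log Y$ term by term at $t=0$. By Lemma \ref{S} we may also differentiate under the integral. The result is
$$D_\varphi H(\Phi)=\int\Big(D_\varphi u(\mu)+u(\mu)\big[\beta\la\dv\varphi,\mu\ra+G((\dv\varphi)\circ\gamma_\Phi,\nu)\big]\Big)d\Q^\beta(\nu)$$
for every $\Phi$. Thus $t\mapsto H(e_{t\varphi}\circ\Phi)$ is differentiable, with derivative at most $C_\beta K(\Phi)^2$ for $|t|\le1$. Apply (\ref{integrated}) to $H$ and $\Pi^\beta$, divide by $t$ and let $t\to0$. We get $\int D_\varphi H\,d\Pi^\beta=-\int HV_\varphi\,d\Pi^\beta$, which is (\ref{ibpf}).

By (\ref{gapbound}) and (\ref{curve}), $|G|\le C\|\varphi\|K^2S$. So (i) and (iii) follow from (\ref{KS}) and Theorem \ref{Pi}. For (ii), apply Lemma \ref{var} conditionally on $\Phi$ and use Theorem \ref{Pi}(i),(ii).
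\end{proof}

\subsection{No Bounded Correction in Higher Dimensions}

For $d=1$ the functions $R_\varphi$ are bounded \cite[Lemma 5.1]{vRS09}. In higher dimensions no choice of a diffuse random measure can achieve this.

\begin{theorem}\label{rigid}
Let $d\ge2$. Let $P$ be a probability measure on $\Pe$ which, for each $\alpha\in C^\infty(M)$, has a bounded logarithmic derivative along $\nabla\alpha$. Then $P$-a.e.\ $\mu$ has finite support.
\end{theorem}

\begin{proof}
The idea is to press mass onto a sphere, which has an exponential cost, and then to bend the sphere in more ways than this cost allows.

{\bf (a)} Let $10\varepsilon$ be smaller than the injectivity radius and fix $o\in M$. Around $o$ use polar coordinates $(x,y)$, where $x\in S^{d-1}$ and $y=\dist(o,\cdot)-5\varepsilon$. Consider the shell $\{|y|<4\varepsilon\}$. Let $\alpha$ be a function of $y$ with $\alpha'(y)=-y\chi(y)$. Here $\chi$ is smooth, positive for $|y|<4\varepsilon$, zero elsewhere, and equal to $1$ near $0$. Let $a$ bound the logarithmic derivative along $\nabla\alpha$. The flow of $\nabla\alpha$ preserves $x$ and the shell, and on each orbit in the shell $|y|=O(e^{-t})$.

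{\bf (b)} Let $Q_1,\dots,Q_n$ be disjoint closed subsets of $S^{d-1}$ and put $C_j=Q_j\times\,]-4\varepsilon,4\varepsilon[$. Assume that with positive probability $\mu(C_j)>0$ for all $j$. We claim that $n\le2a$. For $\vartheta\in[0,\varepsilon]^n$ put
$$A_t(\vartheta)=\Big\{\mu:\ \mu\big(C_j\cap\{|y-\vartheta_j|\le e^{-t/2}\}\big)>\tfrac12\mu(C_j)\ \text{ for all }j\Big\}.$$
If $\mu$ charges all $C_j$, then $(e_{t\nabla\alpha})_*\mu\in A_t(0)$ for all large $t$. By Lemma \ref{flow}(ii) there is $c_1>0$ with $P(A_t(0))\ge c_1e^{-at}$ for large $t$.

Next let $\alpha_j=\chi_j(x)\omega(y)$. Here $\chi_j$ equals $1$ near $Q_j$ and $0$ near the other $Q_i$, while $\omega$ has compact support in $]-4\varepsilon,4\varepsilon[$ and $\omega(y)=y$ for $|y|\le3\varepsilon$. The flow of $\nabla\alpha_j$ preserves $C_j$, translates its middle part in the $y$-direction, and fixes the other $C_i$ pointwise. For large $t$, running these $n$ flows for the times $\vartheta_j$ maps $A_t(0)$ into $A_t(\vartheta)$. Thus $P(A_t(\vartheta))\ge c_2e^{-at}$, with $c_2>0$ independent of $t$ and $\vartheta$.

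The sets $A_t(\vartheta)$ with $\vartheta\in3e^{-t/2}\mathbb Z^n$ are disjoint. Hence $(\varepsilon e^{t/2}/3)^n\,c_2e^{-at}\le1$ for large $t$, which proves the claim.

{\bf (c)} Apply (b) to all finite disjoint families taken from a countable base of closed balls of $S^{d-1}$. It follows that a.s.\ the coordinate $x$ takes only finitely many values on the part of $\operatorname{supp}\mu$ inside the shell. This holds simultaneously for a countable dense set of centres.

Suppose that $\operatorname{supp}\mu$ has an accumulation point. Since $d\ge2$, there are two centres whose shells contain this point and whose radial directions at it are not parallel. The two angular coordinates together form an immersion there, so they are jointly injective on a neighbourhood. This neighbourhood contains only finitely many points of $\operatorname{supp}\mu$, a contradiction.
\end{proof}

\section{Dirichlet Form and Wasserstein Diffusion}

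\subsection{The Dirichlet Form and its Generator}

The Wasserstein gradient of $u(\mu)=f(\la\alpha_1,\mu\ra,\dots,\la\alpha_n,\mu\ra)$ is the vector field $Du(\mu)=\sum_i\partial_if\,\nabla\alpha_i$. For cylinder functions put
$$\Gamma(u,v)(\mu)=\la Du(\mu)\cdot Dv(\mu),\mu\ra,\qquad\E(u,v)=\int\Gamma(u,v)\,d\Pp^\beta .$$

\begin{theorem}\label{form}
{\bf (i)} $\E$ is closable in $L^2(\Pp^\beta)$. Its closure is a regular, strongly local, conservative Dirichlet form with square field $\Gamma$.

{\bf (ii)} Its generator is the Friedrichs extension of the operator given on cylinder functions by
$$Lu=\sum_{i,j}\partial_i\partial_jf\,\la\nabla\alpha_i\cdot\nabla\alpha_j,\mu\ra+\sum_i\partial_if\,R_{\nabla\alpha_i}(\mu)+\beta\sum_i\partial_if\,\la\Delta\alpha_i,\mu\ra .$$

{\bf (iii)} There is a $\Pp^\beta$-reversible diffusion $(\mu_t)$ on $\Pe$ with generator $\frac12L$. If the law of $\mu_0$ is absolutely continuous with respect to $\Pp^\beta$, then for each $\alpha\in C^\infty(M)$
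$$\la\alpha,\mu_t\ra-\frac12\int_0^t\big[\beta\la\Delta\alpha,\mu_r\ra+R_{\nabla\alpha}(\mu_r)\big]dr$$
is a continuous martingale with quadratic variation $\int_0^t\la|\nabla\alpha|^2,\mu_r\ra\,dr$.
\end{theorem}

\begin{proof}
We have $\Gamma(u,v)=\sum_i\partial_if\,D_{\nabla\alpha_i}v$. Applying (\ref{ibpf}) to $v\,\partial_if$ gives $\E(u,v)=-\int v\,Lu\,d\Pp^\beta$, and $Lu\in L^2(\Pp^\beta)$. Thus $L$ is symmetric and nonpositive, which proves closability and (ii). The chain rule for $\Gamma$ on cylinder functions yields the Markov property, the square field and strong locality. Cylinder functions contain the constants and are dense in $C(\Pe)$, and $\Pe$ is compact. So the form is conservative and regular. The diffusion is provided by \cite[Chapter 7]{FOT94}. The last assertion is Dynkin's formula for $\la\alpha,\cdot\ra$ and its square.
\end{proof}

\subsection{Intrinsic Metric and Short Time Asymptotics}

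\begin{theorem}\label{metric}
{\bf (i)} A continuous function $u$ on $\Pe$ is $1$-Lipschitz for $d_W$ if and only if $u\in\Dom(\E)$ and $\Gamma(u,u)\le1$ a.e. Hence the intrinsic metric of $\E$ is $d_W$.

{\bf (ii)} For the stationary diffusion and all nonempty open sets $A,B\subset\Pe$,
$$\lim_{t\to0}t\log\Prob(\mu_0\in A,\ \mu_t\in B)=-\tfrac12d_W(A,B)^2 .$$
\end{theorem}

The use of quasi-invariance in the proof follows \cite[Section 7.3]{vRS09} and \cite{DS20}.

\begin{proof}
{\bf (a)} Let $u$ be $1$-Lipschitz. Fornasier, Savar\'e and Sodini \cite{FSS23} proved that cylinder functions are dense in energy for every finite measure on $\Pe$. That is, there are cylinder functions $u_n\to u$ in $L^2$ such that $\Gamma(u_n,u_n)^{1/2}$ converges in $L^2$ to a function bounded by $1$. Since $\E$ is closed, $u\in\Dom(\E)$ and $\Gamma(u,u)\le1$.

{\bf (b)} Let $u\in\Dom(\E)$ with $\Gamma(u,u)\le1$, and let $u_n\to u$ be cylinder functions converging in the form norm. With $\mu^r=(e_{r\varphi})_*\mu$ we have
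$$|u_n(\mu^t)-u_n(\mu)|\le\int_0^t\Gamma(u_n,u_n)^{1/2}(\mu^r)\,\|\varphi\|_{L^2(\mu^r)}\,dr .$$
For small $t$, Theorem \ref{ibp}(i) and Lemma \ref{flow}(i) allow us to pass to the limit in $L^1(\Pp^\beta)$. Iterating, by quasi-invariance, we get for every $t>0$
\begin{equation}\label{path}
|u(\mu^t)-u(\mu)|\le\int_0^t\|\varphi\|_{L^2(\mu^r)}\,dr\qquad\text{for a.e. }\mu .
\end{equation}

Let $\mu'$ and $\mu''$ each be the uniform distribution on $n$ distinct points. Move the points along minimizing geodesics according to an optimal matching. No two of them collide \cite[Chapter 7]{Vil09}. On a short time interval they therefore trace disjoint arcs, and these are integral curves of one smooth vector field. Composing finitely many such flows and using (\ref{path}), we find a diffeomorphism $h$ isotopic to the identity and a continuous function $\ell$ on $\Pe$ with
\begin{equation}\label{move}
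h_*\mu'=\mu'',\qquad\ell(\mu')=d_W(\mu',\mu''),\qquad|u(h_*\mu)-u(\mu)|\le\ell(\mu)\ \text{ a.e.}
\end{equation}
If $u$ is continuous, the inequality holds at $\mu=\mu'$, because $\Pp^\beta$ has full support. Such pairs $(\mu',\mu'')$ are dense in $\Pe^2$. This proves (i).

{\bf (c)} By the theorem of Hino and Ram\'irez \cite{HR03} for conservative local Dirichlet forms, the limit in (ii) equals $-\frac12\mathsf d(A,B)^2$, where
$$\mathsf d(A,B)=\sup\Big\{\operatorname*{ess\,inf}_Bu-\operatorname*{ess\,sup}_Au:\ u\in\Dom(\E)\cap L^\infty,\ \Gamma(u,u)\le1\Big\}.$$
The choice $u=d_W(\cdot,A)$ shows $\mathsf d(A,B)\ge d_W(A,B)$. For the converse take $\mu'\in A$ and $\mu''\in B$ as above. Apply (\ref{move}) and Theorem \ref{cov} on a small neighbourhood of $\mu'$ in $A$ which $h$ maps into $B$. This gives $\mathsf d(A,B)\le d_W(\mu',\mu'')$.
\end{proof}

\section{The Low Temperature Limit}

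All large deviation principles below have speed $\beta$. We use the abstract G\"artner--Ellis theorem \cite[Corollary 4.6.14]{DZ98} in the following form. Random elements of the compact space $\Pe^n$ satisfy a large deviation principle if their scaled logarithmic Laplace functionals converge on $C(M)^n$ to a finite G\^ateaux differentiable limit. The rate function is then the Legendre transform of the limit. By uniform approximation, it suffices to check the convergence on smooth functions.

\subsection{The Gibbs Structure}

\begin{theorem}\label{static}
For all $f\in C(M)$,
$$\lim_{\beta\to\infty}\frac1\beta\log\int e^{\beta\la f,\mu\ra}\,d\Pp^\beta(\mu)=\log\int e^f\,dm .$$
Hence $(\Pp^\beta)$ satisfies the large deviation principle with rate function $\Ent$.
\end{theorem}

\begin{proof}
We may assume that $f$ is smooth and $\int e^fdm=1$. Fix $\Phi$ and put $F=f\circ\gamma_\Phi$. By (\ref{curve}) there is a diffeomorphism $k$ of $S^1$ with $k'=e^F$. Lemma \ref{cov1} gives
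$$\int e^{\beta\la F,\nu\ra}\,d\Q^\beta(\nu)=\int Y(F,k^{-1}_*\nu)^{-1}\,d\Q^\beta(\nu).$$
Since $S(k^{-1}_*\nu)\le CS(\nu)$, the last integrand lies between $e^{-CK^2S}$ and $e^{CK^2S}$. Integrate over $\Phi$, and use Jensen's inequality for the lower bound. This yields
$$\Big|\log\int e^{\beta\la f,\mu\ra}\,d\Pp^\beta\Big|\le\log\Ex e^{CK^2S}.$$
Expanding the exponential and using (\ref{KS}), we see that the right hand side is $O(\beta^\theta)$ with $\theta<1$. Finally, the Legendre transform of $f\mapsto\log\int e^fdm$ is $\Ent$.
\end{proof}

\subsection{Convergence to the Gradient Flow}

Fix $T>0$ and put $\mu^\beta_t=\mu_{t/\beta}$. For smooth $\alpha:[0,T]\times M\to\R$, Theorem \ref{form} gives
\begin{equation}\label{ito}
d\la\alpha_t,\mu_t^\beta\ra=\la\partial_t\alpha_t+\tfrac12\Delta\alpha_t,\mu^\beta_t\ra\,dt+\frac1{2\beta}R_{\nabla\alpha_t}(\mu_t^\beta)\,dt+dM_t ,
\end{equation}
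where $M$ is a martingale with $d[M]_t=\beta^{-1}\la|\nabla\alpha_t|^2,\mu_t^\beta\ra\,dt$. To allow the time dependence, approximate $\alpha$ by sums of products and use that $\varphi\mapsto R_\varphi\in L^2$ is linear and continuous.

For the stationary process, Theorem \ref{ibp}(iii) and Minkowski's inequality show that $\int_0^T|R_{\nabla\alpha_t}(\mu^\beta_t)|\,dt$ has $L^\beta$-norm $o(\beta)$. By Markov's inequality, for every $\varepsilon>0$
\begin{equation}\label{super}
\lim_{\beta\to\infty}\frac1\beta\log\Prob\Big(\int_0^T|R_{\nabla\alpha_t}(\mu_t^\beta)|\,dt>\varepsilon\beta\Big)=-\infty .
\end{equation}

We may include an interaction. Let $w$ be a smooth symmetric function on $M\times M$, and put $w_\mu=\int w(\cdot,y)\,d\mu(y)$ and $\mathcal W(\mu)=\frac12\la w_\mu,\mu\ra$. Let $\Pp^{\beta,w}$ be the probability measure proportional to $e^{-\beta\mathcal W}\Pp^\beta$. Replacing $\Pp^\beta$ by $\Pp^{\beta,w}$ in $\E$ gives an equivalent Dirichlet form. Let $(\mu_t^{\beta,w})$ be its diffusion, rescaled in time as above.

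\begin{theorem}\label{lln}
Assume that $\mu_0^{\beta,w}\to\varrho_0\in\Pe$ in probability, and that the law of $\mu_0^{\beta,w}$ has entropy $O(\beta)$ relative to $\Pp^{\beta,w}$. Then $\mu^{\beta,w}$ converges in probability in $C([0,T],\Pe)$ to the solution of
$$\partial_t\varrho=\tfrac12\Delta\varrho+\tfrac12\dv(\varrho\nabla w_\varrho)$$
with initial value $\varrho_0$. For $w=0$ the limit is the heat flow.
\end{theorem}

By Theorem \ref{static}, such initial laws exist whenever $\Ent(\varrho_0)<\infty$: condition $\Pp^{\beta,w}$ on slowly shrinking balls around $\varrho_0$.

\begin{proof}
Approximating $w$ in $C^1$ by sums of products extends (\ref{ibpf}) to the functions $ue^{-\beta\mathcal W}$. Hence (\ref{ito}) holds with the additional drift $-\frac12\la\nabla\alpha\cdot\nabla w_\mu,\mu\ra$. Since $\Pp^{\beta,w}\le e^{C\beta}\Pp^\beta$, Theorem \ref{ibp}(iii) holds for $\Pp^{\beta,w}$ too. So (\ref{super}) holds for the new stationary process.

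The path law under consideration has entropy $O(\beta)$ relative to the stationary one. By the entropy inequality, it gives probability $o(1)$ to the event in (\ref{super}). Thus the last two terms of (\ref{ito}) tend to zero in probability, uniformly on $[0,T]$. The remaining drift is bounded and continuous in $\mu$. Therefore the processes are tight, and each limit point is carried by weak solutions starting at $\varrho_0$. For smooth $w$ this McKean--Vlasov equation has only one weak solution.
\end{proof}

\subsection{Fluctuations and Large Deviations}

From now on $w=0$ and the process is stationary.

\begin{theorem}\label{clt}
Let $f_1,\dots,f_n$ be orthonormal in $L^2(m)$ with $\Delta f_j=-\lambda_jf_j$ and $\lambda_j>0$. The processes $\eta_j^\beta(t)=\sqrt\beta\,\la f_j,\mu^\beta_t\ra$ converge in law in $C([0,T],\R^n)$ to independent stationary Ornstein--Uhlenbeck processes
$$d\eta_j=-\tfrac12\lambda_j\eta_j\,dt+\sqrt{\lambda_j}\,dB_j .$$
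\end{theorem}

\begin{proof}
By (\ref{ito}),
$$d\eta^\beta_j=-\tfrac12\lambda_j\eta_j^\beta\,dt+\tfrac1{2\sqrt\beta}R_{\nabla f_j}(\mu^\beta_t)\,dt+dM_j,\qquad d[M_i,M_j]=\la\nabla f_i\cdot\nabla f_j,\mu_t^\beta\ra\,dt .$$
The second term tends to zero in $L^2$ by Theorem \ref{ibp}(ii). By Theorem \ref{static}, $[M_i,M_j]_t\to\lambda_j\delta_{ij}t$ in probability. So $(M_j)$ converges in law to $(\sqrt{\lambda_j}B_j)$, by the martingale central limit theorem.

By stationarity we may start the process at time $-T'$ and solve the linear equation from there. Letting $T'\to\infty$ for fixed $\beta$ shows that $\eta^\beta_j(0)$ is bounded in $L^2$, uniformly in $\beta\ge1$. The contribution of the value at time $-T'$ is therefore $O(e^{-\lambda_jT'/2})$ in $L^2$ on $[0,T]$. Now let $\beta\to\infty$ and then $T'\to\infty$.
\end{proof}

Let $\mathbf B$ be the law of Brownian motion $(X_t)_{t\le T}$ on $M$ with initial distribution $m$. For a curve $\varrho\in C([0,T],\Pe)$ put
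$$\mathcal I(\varrho)=\inf\big\{\Ent(\mathbf Q\,|\,\mathbf B):\ \mathbf Q\text{ is a law on }C([0,T],M)\text{ with marginals }\varrho_t\big\}.$$
By Sanov's theorem and the contraction principle, this is the rate function of the empirical measure process of independent Brownian motions. It is the functional studied by Dawson and G\"artner \cite{DG87}.

\begin{theorem}\label{ldp}
The processes $\mu^\beta$ satisfy the large deviation principle in $C([0,T],\Pe)$ with rate function $\mathcal I$.
\end{theorem}

\begin{proof}
{\bf (a)} Let $\alpha\in C^\infty(M)$ and $\varepsilon>0$. From (\ref{ito}), (\ref{super}) and the exponential martingale inequality we get
$$\lim_{\tau\to0}\limsup_{\beta\to\infty}\frac1\beta\log\Prob\Big(\sup_{|t-r|\le\tau}|\la\alpha,\mu^\beta_t-\mu^\beta_r\ra|>\varepsilon\Big)=-\infty .$$
Since $\Pe$ is compact, the processes are exponentially tight along every sequence $\beta\to\infty$.

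{\bf (b)} Let $0=t_0<\dots<t_n=T$ and $f_0,\dots,f_n\in C^\infty(M)$. As in \cite{KLvR19}, we use the Cole--Hopf transform. Put
$$v_t(x)=\log\mathbf B\Big[\exp\sum_{t_i>t}f_i(X_{t_i})\ \Big|\ X_t=x\Big].$$
Between the times $t_i$ this function is smooth and solves $\partial_tv+\frac12\Delta v+\frac12|\nabla v|^2=0$. Moreover $v_{t_i-}=v_{t_i}+f_i$ and $v_T=0$. Applying (\ref{ito}) on each interval gives
$$\exp\Big(\beta\sum_{i=0}^n\la f_i,\mu^\beta_{t_i}\ra\Big)=e^{\beta\la f_0+v_0,\mu_0^\beta\ra}\cdot\mathcal M\cdot\exp\Big(\frac12\int_0^TR_{\nabla v_t}(\mu^\beta_t)\,dt\Big),$$
where $\mathcal M=\exp(\beta M_T-\frac{\beta^2}2[M]_T)$ satisfies $\Ex[\mathcal M\,|\,\mu_0^\beta]=1$ and $\Ex\mathcal M^2\le e^{C\beta}$.

Compare the left hand side with the product of the first two factors on the right. Both have $L^2$-norm at most $e^{C\beta}$ and mean at least $e^{-C\beta}$. By (\ref{super}) and the Cauchy--Schwarz inequality, the event $\{\int_0^T|R_{\nabla v_t}|\,dt>\varepsilon\beta\}$ contributes a vanishing fraction to either mean. Off this event their ratio lies between $e^{-\varepsilon\beta}$ and $e^{\varepsilon\beta}$. As $\varepsilon$ is arbitrary, Theorem \ref{static} yields
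$$\lim_{\beta\to\infty}\frac1\beta\log\Ex\exp\Big(\beta\sum_i\la f_i,\mu^\beta_{t_i}\ra\Big)=\log\int e^{f_0+v_0}\,dm=\log\mathbf B\Big[\exp\sum_if_i(X_{t_i})\Big].$$

{\bf (c)} The right hand side is also the scaled logarithmic Laplace functional for independent Brownian motions. So the finite dimensional distributions of the two families satisfy large deviation principles with the same rate functions. By (a), the projective limit theorem and the inverse contraction principle \cite[Theorems 4.6.1 and 4.2.4]{DZ98}, the processes $\mu^\beta$ satisfy the large deviation principle in $C([0,T],\Pe)$. Its rate function is the supremum of the finite dimensional ones, and hence equals $\mathcal I$.
\end{proof}

\end{document}
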